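# Cosmetic crossings and the sum of the correction terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boninger proved that a link has no non-nugatory cosmetic crossing change if it bounds a definite Seifert surface and its branched double cover is an L-space. This covers all special alternating knots. We give a shorter proof, replacing the sutured manifold theory and all arguments about Seifert surfaces by one summation of the Ozsváth–Szabó inequality for correction terms. The definiteness hypothesis turns out to be unnecessary.

## 1. Introduction

Links and manifolds are smooth and oriented, and $\cong$ denotes orientation-preserving diffeomorphism. Homology has integer coefficients unless indicated. We write $\Sigma(L)$ for the double cover of $S^3$ branched over $L$. An *L-space* is a rational homology sphere $Y$ with $\operatorname{rk}\widehat{HF}(Y)=|H_1(Y)|$.

A *crossing disk* for $L$ is a disk $D$ whose interior meets $L$ transversely in two points of opposite sign, and whose boundary misses $L$. A *crossing change* at $D$ inserts a full twist, of either sign, in the two strands through $D$. It is *cosmetic* if the resulting oriented link is isotopic to $L$. It is *nugatory* if $\partial D$ bounds a disk in $S^3-L$.

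### Previous results

Lidman and Moore [LM] showed that a cosmetic crossing change on a knot $L$ is nugatory if $\Sigma(L)$ is an L-space and the arc in $D$ joining the two strands lifts to a null-homologous knot in $\Sigma(L)$. The remaining difficulty is to prove that this lift is null-homologous. They did so when $H_1(\Sigma(L))$ is a sum of cyclic groups of square-free order. Ito [I] treated further cases using the Casson–Walker invariant.

Boninger [B1, Theorem 3.2] proved that cosmetic crossing changes are nugatory for every link $L$ such that

1. $L$ bounds a definite Seifert surface, and
2. $\Sigma(L)$ is an L-space.

He deduced the case of special alternating knots [B1, Theorem 1.2]. His proof uses Gabai's sutured manifold theory, through Scharlemann and Thompson [ST], to find a taut Seifert surface adapted to $D$. It then analyzes the Gordon–Litherland form of that surface. A later paper [B2] treats knots satisfying (2) and a condition on the Alexander polynomial.

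The proof in [B1] is the simplest proof of its main theorem that I know. This account and the references are from memory, as I could not search the literature.

### What is new

**Theorem.** *Let $L\subset S^3$ be an oriented link such that $\Sigma(L)$ is an L-space. Then every cosmetic crossing change on $L$ is nugatory.*

This is Boninger's theorem with hypothesis (1) deleted. Non-split alternating links, and more generally quasi-alternating links, have L-space branched double covers [OS2, §3]. So the Theorem covers special alternating knots, and indeed all alternating knots.

The new ingredient is the Lemma in §3, which shows directly that the lift is null-homologous. The passage to the branched cover and back follows the strategy of [LM], and the skein argument in Step 2 appears in the appendix of [B1]. We prove both here, and assume no result of either paper. Sums of correction terms were used earlier to study cosmetic surgery, for example by Ni and Wu [NW].

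## 2. Quoted results

Besides textbook topology, we use three published theorems. The last two are also inputs to the proof in [B1].

**(A) The correction term inequality** (Ozsváth–Szabó [OS1, §9]). *Let $W$ be a negative definite cobordism from $Y$ to $Y'$, where $Y$ and $Y'$ are rational homology spheres and $b_1(W)=0$. For every $\mathfrak s\in\operatorname{Spin}^c(W)$,*
$$d(Y',\mathfrak s|_{Y'})-d(Y,\mathfrak s|_Y)\ \ge\ \frac{c_1(\mathfrak s)^2+b_2(W)}4 .$$

Here $d(Y,\mathfrak t)\in\mathbb Q$ is the correction term, an invariant of the oriented $\operatorname{Spin}^c$ manifold $(Y,\mathfrak t)$. In particular,
$$\delta(Y)=\sum_{\mathfrak t\in \operatorname{Spin}^c(Y)}d(Y,\mathfrak t)$$
is an invariant of the oriented manifold $Y$.

**(B) The surgery characterization of the unknot** (Gainullin [G], for slopes $1/n$). *Let $J$ be a null-homologous knot in an L-space $Y$. If $Y_{1/n}(J)\cong Y$ for some integer $n\ne0$, then $J$ bounds an embedded disk.*

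**(C) The equivariant Dehn lemma** (Meeks–Yau [MY]; see also [E]). *Let $\tau$ be an orientation-preserving involution of a compact oriented 3-manifold $N$. Let $\lambda\subset\partial N$ be a simple closed curve that is null-homotopic in $N$ and disjoint from $\tau\lambda$. Then $\lambda$ bounds a properly embedded disk $E\subset N$ with $E\cap\tau E=\varnothing$.*

## 3. A monotonicity lemma

Write $N(\alpha)$ for the Dehn filling of a knot exterior $N$ along the slope $\alpha$.

**Lemma.** *Let $J$ be a knot in a rational homology sphere, with exterior $N$ and meridian $\mu$. Suppose $J$ has a longitude $\lambda$ (so $\mu\cdot\lambda=\pm1$) of finite order $k$ in $H_1(N)$. Put $Y_n=N(\mu+n\lambda)$. If $k>1$, then $\delta(Y_n)$ is a strictly monotone function of $n\in\mathbb Z$.*

*Proof.* Orient $J$ parallel to $\lambda$. Reversing $\lambda$ only replaces $n$ by $-n$, so we may assume $\operatorname{lk}(J,\mu)=1$.

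Fix $n$ and put $\mu_n=\mu+n\lambda$. This class generates $H_1(N;\mathbb Q)=\mathbb Q$. Hence $H_1(Y_n)=H_1(N)/\langle\mu_n\rangle$ is finite, and $\lambda$ still has order $k$ in it. Let $J_n\subset Y_n$ be the core of the filling, oriented parallel to its longitude $\lambda$. Then $\operatorname{lk}(J_n,\mu_n)=1$ because $\mu_n\cdot\lambda=\mu\cdot\lambda$, and $\operatorname{lk}(J_n,\lambda)=0$ because $k\lambda$ bounds in $N$.

Attach a 2-handle to $Y_n\times[0,1]$ along $J_n$ with framing $\lambda-\mu_n=-\mu_{n-1}$. This gives a cobordism $W$ from $Y_n$ to $Y_{n-1}$ with $b_1(W)=0$. Let $C$ be the core of the handle, extended down to $Y_n$, and let $C'$ be the cocore. Since $[J_n]$ has order $k$, the group $H_2(W)$ is infinite cyclic, generated by a class $F$ that maps to $k[C]\in H_2(W,Y_n)$. Thus
$$F\cdot F=k^2\operatorname{lk}(J_n,\lambda-\mu_n)=-k^2,\qquad F\cdot C=-k,\qquad F\cdot C'=\pm k .$$
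In particular, $W$ is negative definite. For $\mathfrak s\in\operatorname{Spin}^c(W)$ put $h(\mathfrak s)=\langle c_1(\mathfrak s),F\rangle$, so that $c_1(\mathfrak s)^2=-h(\mathfrak s)^2/k^2$.

Let $Y$ be either end of $W$. Since $W$ is built on $Y$ with one 2-handle, there is an exact sequence
$$\mathbb Z=H^2(W,Y)\to H^2(W)\to H^2(Y)\to0 .$$
The image of the first map is generated by $\operatorname{PD}[C']$ if $Y=Y_n$, and by $\operatorname{PD}[C]$ if $Y=Y_{n-1}$. So every $\operatorname{Spin}^c$ structure on $Y$ extends over $W$, uniquely up to adding multiples of that generator. For both ends, adding the generator changes $h$ by $\pm2k$. Therefore the single set
$$S=\{\mathfrak s\in\operatorname{Spin}^c(W): -k<h(\mathfrak s)\le k\}$$
restricts bijectively onto both $\operatorname{Spin}^c(Y_n)$ and $\operatorname{Spin}^c(Y_{n-1})$. Summing (A) over $S$ gives
$$\delta(Y_{n-1})-\delta(Y_n)\ \ge\ \frac14\sum_{\mathfrak s\in S}\Bigl(1-\frac{h(\mathfrak s)^2}{k^2}\Bigr).\tag{$*$}$$

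Every term on the right is nonnegative. Since $c_1(\mathfrak s)$ is characteristic and $H^2(W)\to\operatorname{Hom}(H_2(W),\mathbb Z)$ is onto, $h$ takes every integer value congruent to $k$ modulo 2. If $k>1$, the value $k-2$ lies strictly between $-k$ and $k$, and it contributes a positive term. Hence $\delta(Y_{n-1})>\delta(Y_n)$. $\square$

## 4. Proof of the Theorem

Suppose a crossing change at $D$ turns $L$ into an isotopic link $L'$. Let $\tau$ be the covering involution of $\Sigma(L)$.

**Step 1: the crossing change lifts to a surgery.** This is the Montesinos trick. Thicken $D$ to a ball $B=D\times[-1,1]$ meeting $L$ in two vertical arcs. The preimage of $D$ in $\Sigma(L)$ is an annulus, whose two boundary circles $\lambda$ and $\tau\lambda$ are the lifts of $\partial D$. So the preimage of $B$ is a solid torus with longitude $\lambda$. Let $J$ be its core, $\mu$ its meridian, and $N$ its exterior.

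The tangle $L'\cap B$ is obtained from $L\cap B$ by rotating the levels $D\times\{t\}$ through an angle running from $0$ to $\pm2\pi$. On $\partial B$ this map is a Dehn twist about $\partial D$. It lifts to two Dehn twists of the same sign about the parallel curves $\lambda$ and $\tau\lambda$. Hence
$$\Sigma(L)=N(\mu),\qquad \Sigma(L')\cong N(\mu\pm2\lambda).$$

**Step 2: $\lambda$ has finite order in $H_1(N)$.** Form $L_0$ by replacing $L\cap B$ with two trivial arcs, one above $D$ and one below. Then $D$ lifts to two meridian disks of the new solid torus over $B$, so $\Sigma(L_0)\cong N(\lambda)$.

The strands through $D$ are oppositely oriented, so $L_0$ is the oriented smoothing of the changed crossing. The skein relation for the Conway polynomial gives
$$\pm z\nabla_{L_0}=\nabla_L-\nabla_{L'}=0.$$
Thus $\det L_0=0$, which means that $H_1(N(\lambda);\mathbb Q)\neq0$. Since $H_1(N;\mathbb Q)=\mathbb Q$, the class of $\lambda$ must vanish in $H_1(N;\mathbb Q)$.

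**Step 3: $\lambda$ bounds a disk in $N$.** The isotopy from $L$ to $L'$ gives $N(\mu)\cong N(\mu\pm2\lambda)$, so these two manifolds have the same $\delta$. By the Lemma, $\lambda=0$ in $H_1(N)$. Thus $J$ is null-homologous with Seifert longitude $\lambda$, and $\pm\frac12$-surgery on $J$ returns the L-space $\Sigma(L)$. By (B), $J$ is an unknot, so its Seifert longitude $\lambda$ bounds a disk in $N$.

**Step 4: the disk descends.** By (C), $\lambda$ bounds an embedded disk $E\subset N$ with $E\cap\tau E=\varnothing$. Such a disk contains no fixed point of $\tau$, and the covering map is injective on it. Its image is therefore an embedded disk in $S^3-L$ with boundary $\partial D$. The crossing change is nugatory. $\blacksquare$

## 5. Remarks

**Comparison with [B1].** Both proofs use the Montesinos trick, the skein relation, (B) and (C). The following parts of the earlier proof are no longer needed:

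- the Gabai–Scharlemann–Thompson theorem on tautness under Dehn filling;
- the lemma relating taut and definite surfaces, with its use of signature and nullity;
- the two cases for the crossing arc, one handled by lifting a subsurface and the other by comparing Gordon–Litherland matrices;
- the separate case of a $\tau$-invariant disk, which we avoid by applying (C) to the specific curve $\lambda$.

The only addition is the Lemma. Its one non-elementary input, (A), is a basic fact of Heegaard Floer theory, on which the earlier proof already depends through (B).

**A numerical check (not used above).** The branched double covers of the pretzel knots $P(3,n,-3)$ form a family as in the Lemma, with $k=3$ and $|H_1|=9$. On $S$, the function $h$ takes each of the values $-1,1,3$ three times, so the right side of $(*)$ is $4/3$. For $n=0$ the cover is $L(3,1)\,\#\,{-L(3,1)}$, with $\delta=0$. For $n=\pm1$ the covers are the two orientations of $L(9,2)$, with $|\delta|=4/3$. So $(*)$ is sharp in this example.
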